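\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Frac}{Frac}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
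\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Multiplier ideals do not reduce to test ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiplier ideal of a $\QQ$-Gorenstein ring becomes the test ideal after reduction modulo large primes, and the same has been expected of all normal rings. We show that this is false: there is an isolated rational singularity over $\QQ$ for which the two ideals differ at every large prime. It is built from a line bundle whose positive powers have no sections, although all but finitely many of its reductions are big. In dimension 3, the least possible, we find a ring whose test ideals are not the reductions of any ideal. We also prove that, for every normal ring, the two ideals do agree after an arbitrarily small perturbation.
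\end{abstract}

\maketitle

\section{Introduction}

This note is about the following question on a normal domain $R$, finitely generated over a field of characteristic 0:

\begin{question}\label{q1}
Is the test ideal of a general reduction modulo $p$ of $R$ equal to the reduction of the multiplier ideal of $R$?
\end{question}

Reduction modulo $p$ is the way in which $F$-singularities say something in characteristic 0. Koley and Varbaro \cite{KV}, for instance, use it to produce squarefree initial ideals from $F$-splittings, and to rule them out by means of $F$-injectivity. Their arguments work because a Gr\"obner basis is a finite datum, and so survives modulo almost every prime. The test ideal $\tau$ involves all the powers of the Frobenius at once. Still, Smith \cite{Sm} and Hara \cite{Ha} proved that Question \ref{q1} has a positive answer when $R$ is $\QQ$-Gorenstein, and this is one of the foundations of the subject. Since de Fernex and Hacon \cite{dFH} defined the multiplier ideal $\JJ(R)$ of any normal ring, the general case has been an open problem (see \cite[Remark 6.2]{Sc}). The answer is positive if $R$ is numerically $\QQ$-Gorenstein, in particular in dimension 2 \cite{dFDTT}, and if the anticanonical algebra of $R$ is finitely generated \cite{CEMS}.

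In Theorem \ref{t:main} we show that the answer is negative, and that it cannot be rescued by passing to an infinite set of primes: there is a graded $\QQ$-algebra $R$ with an isolated rational singularity such that
\[\JJ(R)_p\subsetneq \tau(R_p)\quad\text{for all }p\gg 0.\]
In Theorem \ref{t:three} we show that the equality already fails in dimension 3, for a ring whose test ideals do not come from any ideal in characteristic 0.

\bigskip

Both rings are cones over double covers, designed so that the two ideals detect whether a given line bundle is big. Positivity is known to change modulo infinitely many primes, by work of Han and Monsky \cite{HM}, Brenner \cite{Br} and Langer \cite{La}; see also \cite{BK} for the analogous behaviour of tight closure. Such an example is enough for Theorem \ref{t:three}. For Theorem \ref{t:main} we need a line bundle that is not big but becomes big modulo \emph{every} large prime, and we construct one in Theorem \ref{t:big}. The construction is inspired by Lesieutre's example of a real divisor whose nefness is not an open condition \cite{Le}, and it uses projective bundles in the manner of Cutkosky \cite{Cu}.

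\bigskip

The inclusion $\JJ(R)_p\subset\tau(R_p)$ always holds for $p\gg0$, so one is led to ask:

\begin{question}\label{q2}
How much larger than the multiplier ideal can the test ideal be?
\end{question}

Theorem \ref{t:perturb} says that the difference disappears under an arbitrarily small perturbation. If $\fa\neq0$ is an ideal vanishing on the singular locus and $0\leq s<t$, then $\tau(R_p,\fa_p^t)\subset\JJ(R,\fa^s)_p$ for $p\gg0$. Hence the two ideals of the pair $(R,\fa^t)$ agree for every $t>0$ that is not a jumping number. It also follows that a singularity is of klt type if the $F$-signatures of its reductions stay away from 0 (Corollary \ref{c:signature}). We do not decide whether strong $F$-regularity of the reductions alone is enough for this, which is the local form of a question of Schwede and Smith \cite{SS}.

\section{Reductions modulo $p$}

In this note varieties are geometrically integral, and so are the spectra of the finitely generated domains over a field that we consider. Line bundles are written additively, and $\boxtimes$ denotes the external product.

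Given finitely many varieties, morphisms and coherent sheaves over a field $K$ of characteristic 0, we choose models of them over a finitely generated $\ZZ$-algebra $A\subset K$. A subscript $\mu$ denotes the fibre over a closed point $\mu\in\Spec A$. A statement holds \emph{for general $\mu$} if it holds at all the closed points of a nonempty open subset. When $K=\QQ$ we write $p$ instead of $\mu$. We freely use the standard consequences of generic flatness. Thus smoothness, normality, ampleness, the reflexivity of a given module, the cohomology of a given sheaf and the section ring of a given ample line bundle are all preserved for general $\mu$.

A big line bundle stays big for general $\mu$. The purpose of this section is to show that a line bundle which is not big can become big at all large primes.

\bigskip

Consider the nodal cubic $xyz=x^3-y^3$ in $\PP^2_\QQ$. Its smooth points are the points $[\lambda:\lambda^2:1-\lambda^3]$ with $\lambda\neq0$. Suppose that a form of degree $d$ does not vanish at the node $[0:0:1]$. Substituting the parametrization, we get a polynomial of degree $3d$ in $\lambda$ whose leading coefficient is $(-1)^d$ times its constant term. So the product of its roots is 1. Conversely, three points whose parameters have product 1 are collinear.

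Let $S$ be the blow-up of $\PP^2_\QQ$ at the ten points of the cubic with parameters
\[(\lambda_1,\ldots,\lambda_{10})=(2,\ 3,\ 1/6,\ 5,\ 7,\ 11,\ 13,\ 17,\ 19,\ 23).\]
Write $H$ for the pull-back of a line and $E_1,\ldots,E_{10}$ for the exceptional curves. Let $D\sim-K_S$ be the strict transform of the cubic. Let $\Lambda\sim H-E_1-E_2-E_3$ be the strict transform of the line through the first three points; it is disjoint from $D$. Set
\[U=7H-3E_1-2(E_2+\cdots+E_{10}),\qquad \Theta=U-\sqrt2\,\Lambda.\]
One computes
\begin{equation}\label{eq:int}
D^2=-1,\qquad U^2=4,\qquad \Lambda^2=-2,\qquad U\cdot\Lambda=U\cdot D=\Lambda\cdot D=0.
\end{equation}
In particular $\Theta^2=\Theta\cdot D=0$ and $\Theta\cdot H>0$.

\begin{lemma}\label{l:nef}
The $\RR$-divisor $\Theta$ is nef on $S$.
\end{lemma}

\begin{proof}
We work over $\overline\QQ$. By the Hodge index theorem, $\Theta\cdot G\geq0$ for every class $G$ such that $G^2\geq0$ and $G\cdot H\geq0$. So it is enough to consider an irreducible curve $C\neq D$ with $C^2<0$.

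Assume that $D\cdot C>0$. The adjunction formula gives $C^2-D\cdot C\geq-2$, hence $C^2=-1$ and $D\cdot C=1$. Then $(C+D)^2=0$, and $\Theta\cdot C=\Theta\cdot(C+D)\geq0$.

Assume now that $D\cdot C=0$, so that $C$ is disjoint from $D$. Then $C\sim dH-\sum m_iE_i$ is the strict transform of a plane curve of degree $d>0$. This curve meets the cubic only at the ten points, with intersection multiplicities $m_i$. Therefore $\sum m_i=3d$ and
\[1=\prod_i\lambda_i^{m_i}=2^{m_1-m_3}\,3^{m_2-m_3}\,5^{m_4}\cdots23^{m_{10}}.\]
It follows that $m_1=m_2=m_3=d$ and that the other $m_i$ vanish. So $C\sim d\Lambda$ and $\Theta\cdot C=2\sqrt2\,d>0$.
\end{proof}

\begin{lemma}\label{l:bigp}
The $\RR$-divisor $\Theta$ is big on $S_p$ for all $p\gg0$.
\end{lemma}

\begin{proof}
Take $p>3$ such that the $\lambda_i$ are distinct and nonzero modulo $p$. We keep the same names for the divisors on $S_p$, so that \eqref{eq:int} still holds. Since $2(p-1)^2$ is not a square, Pell's equation provides positive integers $m,n$ such that
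\[n^2-2m^2=1\qquad\text{and}\qquad (p-1)\mid m.\]
We claim that $W=mU-n\Lambda$ is linearly equivalent to an effective divisor.

We have $W^2=-2$ and $K_{S_p}\cdot W=0$, so $\chi(W)=0$ by Riemann--Roch. The line bundle $\OO_D(\Lambda)$ is trivial, while $\OO_D(U)$ belongs to $\Pic^0(D)\cong\FF_p^{\times}$. Hence $\OO_D(W)\cong\OO_D$, and we get an exact sequence
\[H^1(S_p,W)\longrightarrow H^1(D,\OO_D)\longrightarrow H^2(S_p,W-D).\]
The last group is dual to $H^0(S_p,-W)$, which vanishes because $W\cdot H=7m-n>0$. The middle group is not zero. So $h^1(W)>0$. Also $h^2(W)=h^0(-D-W)=0$, and therefore $h^0(W)=h^1(W)>0$. This proves the claim.

Now $\Theta\cdot W=2\sqrt2(\sqrt2\,m-n)<0$. For small $\varepsilon>0$ we thus have
\[(\Theta-\varepsilon W)^2=-2\varepsilon\,\Theta\cdot W-2\varepsilon^2>0,\qquad(\Theta-\varepsilon W)\cdot H>0.\]
So $\Theta-\varepsilon W$ is big. Since $W$ is effective, $\Theta$ is big too.
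\end{proof}

\begin{theorem}\label{t:big}
There are a $\PP^1$-bundle $P\to S\times S$ over $\QQ$ and a line bundle $M$ on $P$, of degree 1 on the fibres, such that:
\begin{enumerate}
\item $H^0(P,kM)=0$ for all $k>0$;
\item $M_p$ is big on $P_p$ for all $p\gg0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $x\in\RR$ consider the class
\[G_x=(U-x\Lambda)\boxtimes(xU-2\Lambda)\]
on $S\times S$. Let $P=\PP(\OO(G_1)\oplus\OO(G_2))$ and $M=\OO_P(1)$. Then $H^0(P,kM)$ is the direct sum of the spaces $H^0(S\times S,kG_x)$ with $x\in[1,2]$ and $kx\in\ZZ$.

(1). If one of these summands is not zero, then $k(U-x\Lambda)$ and $k(xU-2\Lambda)$ are both effective by the K\"unneth formula. Lemma \ref{l:nef} gives
\[0\leq\Theta\cdot(U-x\Lambda)=2\sqrt2(\sqrt2-x),\qquad 0\leq\Theta\cdot(xU-2\Lambda)=4(x-\sqrt2).\]
This is impossible, because $x$ is rational.

(2). We have $G_{\sqrt2}=\Theta\boxtimes\sqrt2\,\Theta$, which is big on $S_p\times S_p$ by Lemma \ref{l:bigp}. The big cone is open, so $G_x$ is big on $S_p\times S_p$ for some rational $x\in(1,2)$, depending on $p$. Thus a positive integral combination of $G_1$ and $G_2$ is big, and this implies that $M_p$ is big (cf. \cite[Lemma 2.3.2]{Laz}).
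\end{proof}

\section{Test ideals and multiplier ideals}

Let $R$ be a normal domain of dimension $d$, finitely generated over a perfect field. Fix a nonzero rational $d$-form $\omega$ whose divisor $K_R$ on $\Spec R$ is effective, and consider the divisorial ideals
\[I_m=R(-mK_R)\subset R.\]
If $E$ is a prime divisor on a smooth variety birational to $\Spec R$ and $\eta$ is a rational $d$-form, we set $w_E(\eta)=\ord_E(\eta)+1$. Let $\fa\subset R$ be a nonzero ideal and $t\geq0$ a real number.

\begin{definition}[\cite{dFH}]\label{d:mult}
Assume that the characteristic is 0, and let $Y\to\Spec R$ be a log resolution of $\fa I_m$. The ideal $\JJ_m(R,\fa^t)$ consists of the $f\in R$ such that
\begin{equation}\label{eq:mult}
w_E(f\omega)>\frac{\ord_E(I_m)}{m}+t\ord_E(\fa)\quad\text{for all prime divisors }E\subset Y.
\end{equation}
The \emph{multiplier ideal} $\JJ(R,\fa^t)$ is the largest of the ideals $\JJ_m(R,\fa^t)$, $m\geq1$.
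\end{definition}

It is proved in \cite[Sections 4 and 5]{dFH} that these ideals do not depend on $\omega$ or $Y$, and that there is a largest one. It is also proved there that $\JJ(R,\fa^t)$ is the largest of the usual multiplier ideals $\JJ(R,\Delta,\fa^t)$, where $\Delta\geq0$ and $K_R+\Delta$ is $\QQ$-Cartier. We write $\JJ(R)$ when $t=0$. So $\JJ(R)=R$ if and only if $R$ is \emph{of klt type}, that is, $(R,\Delta)$ is klt for some $\Delta$.

In characteristic $p>0$ we always write $q=p^e$. We view an element of $\Hom_R(F^e_*R,R)$ as an additive map $\varphi:R\to R$ such that $\varphi(a^qr)=a\varphi(r)$.

\begin{definition}
Assume that the characteristic is $p>0$. The \emph{test ideal} $\tau(R,\fa^t)$ is the smallest nonzero ideal $J\subset R$ such that
\[\varphi\big(\fa^{\lceil t(q-1)\rceil}J\big)\subset J\quad\text{for all }e\geq1\text{ and }\varphi\in\Hom_R(F^e_*R,R).\]
We write $\tau(R)$ when $t=0$.
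\end{definition}

Starting from $R$ in characteristic 0, one has
\begin{equation}\label{eq:known}
\JJ(R,\fa^t)_\mu\subset\tau(R_\mu,\fa_\mu^t)\quad\text{for general }\mu.
\end{equation}
This follows from the comparison theorem for pairs \cite{HY,Ta}, applied to a divisor $\Delta$ that computes $\JJ(R,\fa^t)$; see \cite{dFDTT}.

We will describe the maps $\varphi$ by means of the trace of the Frobenius (cf. \cite[Section 1.3]{BrKu}). This is the additive operator $\Tr^e$ on rational forms of top degree such that $\Tr^e(f^q\eta)=f\Tr^e(\eta)$ and, in local coordinates at a smooth point,
\[\Tr^e\Big(x_1^{a_1}\cdots x_d^{a_d}\,\frac{dx_1\cdots dx_d}{x_1\cdots x_d}\Big)=x_1^{a_1/q}\cdots x_d^{a_d/q}\,\frac{dx_1\cdots dx_d}{x_1\cdots x_d}.\]
The right hand side is read as 0 unless $q$ divides all the $a_i$. The trace commutes with generically \'etale pull-backs, with external products and with extensions of the perfect ground field. The formula shows that
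\begin{equation}\label{eq:order}
w_E(\Tr^e(\eta))\geq w_E(\eta)/q.
\end{equation}
On a smooth variety $Z$, the trace induces a map $H^0(Z,K_Z+qG)\to H^0(Z,K_Z+G)$ for every line bundle $G$. Finally, by duality for the Frobenius, every $\varphi\in\Hom_R(F^e_*R,R)$ is given by
\begin{equation}\label{eq:maps}
\varphi(f)\,\omega=\Tr^e(\sigma f\omega)\quad\text{for some }\sigma\in I_{q-1}.
\end{equation}

\subsection{Cones and double covers}

In this subsection the ground field $K$ is perfect. Let $Z$ be a smooth projective variety of positive dimension, let $L$ be an ample line bundle on $Z$, and set
\[R=\bigoplus_{j\geq0}H^0(Z,jL),\qquad M_Z=L-K_Z.\]
The ring $R$ is normal. The total space $Y_0$ of $-L$ is a resolution of $\Spec R$, which is an isomorphism away from the vertex. The exceptional divisor is the zero section $E\cong Z$, and $\ord_E(f)$ is the lowest degree occurring in $f\in R$.

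\begin{proposition}\label{p:notbig}
Assume that $M_Z$ is not big. Then $\JJ(R)\subset R_{\geq2}$ in characteristic 0, and $\tau(R)\subset R_{\geq2}$ in positive characteristic.
\end{proposition}

\begin{proof}
Set $w=w_E(\omega)$. We claim that
\begin{equation}\label{eq:claim}
\ord_E(\sigma)\geq m(w+1)\quad\text{for all }m\geq1\text{ and }0\neq\sigma\in I_m.
\end{equation}
The divisor of $\sigma\omega^{-m}$ on $Y_0$ is $maE+\Gamma$, where $a=\ord_E(\sigma)/m-w+1$ and $\Gamma$ is effective and does not contain $E$. So $-mK_{Y_0}\sim maE+\Gamma$. Since $E|_E\sim-L$ and $K_{Y_0}|_E\sim K_Z+L$, restricting to $E$ we find
\[M_Z\sim_\QQ(2-a)L+\frac1m\Gamma|_E.\]
As $M_Z$ is not big, $a\geq2$. This is \eqref{eq:claim}.

In characteristic 0, choose in Definition \ref{d:mult} a resolution dominating $Y_0$. If $f\in\JJ_m(R)$, then $\ord_E(f)+w>w+1$, so $f\in R_{\geq2}$.

In characteristic $p$, let $f\in R_{\geq2}$ and let $\varphi$ and $\sigma$ be as in \eqref{eq:maps}. Then
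\[w_E(\sigma f\omega)\geq(q-1)(w+1)+2+w>q(w+1).\]
By \eqref{eq:order} we get $\ord_E(\varphi(f))+w>w+1$. So $R_{\geq2}$ is stable under all the maps $\varphi$, and hence it contains $\tau(R)$.
\end{proof}

\begin{lemma}\label{l:degone}
Assume that $K$ has characteristic $p>0$, and let $c\in\tau(R)\cap R_j$. If $\eta\in H^0(Z,K_Z+qM_Z)$ is divisible by $c$, then the element $\Tr^e(\eta)$ of $H^0(Z,K_Z+M_Z)=R_1$ belongs to $\tau(R)$.
\end{lemma}

\begin{proof}
Write $\eta=\eta'c$. If $i\in\ZZ$ and $r\in R_{j+qi}$, then $\eta'r$ is a section of $K_Z+q(M_Z+iL)$, so we can set $\varphi(r)=\Tr^e(\eta'r)\in R_{1+i}$. Let $\varphi$ be zero in the degrees not congruent to $j$ modulo $q$. Then $\varphi\in\Hom_R(F^e_*R,R)$, and $\Tr^e(\eta)=\varphi(c)\in\tau(R)$.
\end{proof}

If $M_Z$ is big and $c\neq0$, nonzero sections $\eta$ as in the lemma exist for $q\gg0$. However, their traces might all vanish. To prevent this we take $Z$ to be a double cover.

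Assume that the characteristic is not 2. Let $V$ be a smooth projective variety, $B$ an ample line bundle on $V$ and $g\in H^0(V,2B)$ a section with smooth zero divisor. The double cover $\pi:Z\to V$ given by $y^2=g$ is a smooth variety, and
\[K_Z=\pi^*(K_V+B),\qquad\pi_*\OO_Z=\OO_V\oplus\OO_V(-B).\]
In characteristic $p>2$, for a line bundle $G$ on $V$ and $h\in H^0(V,K_V+B+qG)$, we have
\begin{equation}\label{eq:cover}
\Tr^e(\pi^*h)=\pi^*\Tr^e\big(hg^{(q-1)/2}\big).
\end{equation}
Indeed, locally $\pi^*h$ is the form $h\,dx/y=y^{-q}hg^{(q-1)/2}dx$, where $dx$ generates the canonical bundle of $V$.

The next lemma rests on the special role of the monomial $x_1^{q-1}\cdots x_n^{q-1}$, as do the splitting criteria in \cite[Section 1.3]{BrKu} and \cite[Section 3]{KV}.

\begin{lemma}\label{l:square}
Assume that $K$ has characteristic $p>2$, and that $B$ is the $k$th multiple of a very ample line bundle for some $k\geq n=\dim V$. For every nonzero $h\in H^0(V,K_V+B+qG)$ there is $g'\in H^0(V,2B)\otimes_K\overline K$ such that $\Tr^e(hg'^{(q-1)/2})\neq0$.
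\end{lemma}

\begin{proof}
We can assume $K=\overline K$. Pick a point $z\in V$ where $h$ does not vanish. Choose sections $x_0,\ldots,x_n$ of the very ample line bundle such that $x_0(z)\neq0$ and $x_1/x_0,\ldots,x_n/x_0$ are local coordinates centred at $z$. Set $g'=(x_0^{k-n}x_1\cdots x_n)^2$. Where $x_0=1$ we have $g'^{(q-1)/2}=(x_1\cdots x_n)^{q-1}$. So, in local trivializations, the value of $\Tr^e(hg'^{(q-1)/2})$ at $z$ is $h(z)^{1/q}\neq0$.
\end{proof}

\subsection{Conclusions}

The section $g'$ of Lemma \ref{l:square} depends on $h$, and so on $p$. To deal with all the primes at once we use a double cover in which every section of $2B$ occurs as the branch equation of a fibre.

\begin{theorem}\label{t:main}
There is a normal graded domain $R$, finitely generated over $R_0=\QQ$ and with an isolated rational singularity, such that
\[\JJ(R)_p\subsetneq\tau(R_p)\quad\text{for all }p\gg0.\]
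More precisely, $\JJ(R)\subset R_{\geq2}$, while $\tau(R_p)$ contains a nonzero element of degree 1 for all $p\gg0$.
\end{theorem}

\begin{proof}
Let $P$ and $M$ be as in Theorem \ref{t:big}. Let $B$ be the $k$th multiple of a very ample line bundle on $P$, and set $L_P=K_P+B+M$. We take $k\geq\dim P$ so large that $L_P$, $B+M$ and $L_P+M$ are ample. Fix a basis $g_0,\ldots,g_N$ of $H^0(P,2B)$, let $\PP^N$ have coordinates $s_0,\ldots,s_N$, and set
\[V=P\times\PP^N,\qquad B_V=B\boxtimes\OO(1),\qquad M_V=M\boxtimes\OO(N+1).\]
A section of $2B_V$ has the form $g=\sum_ig_i\boxtimes Q_i$, where the $Q_i$ are quadrics in $s_0,\ldots,s_N$. Choose $g$ over $\QQ$ general enough that its zero divisor is smooth and that $Q_0,\ldots,Q_N$ have no common zero in $\PP^N$. Let $\pi:Z\to V$ be the double cover given by $g$. The line bundle
\[L=K_Z+\pi^*M_V=\pi^*\big(L_P\boxtimes\OO(1)\big)\]
is ample, and we let $R=\bigoplus_{j\geq0}H^0(Z,jL)$.

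\bigskip

{\bf The ring $R$ has rational singularities.} The $i$th cohomology group of the structure sheaf of the resolution $Y_0$ is $\bigoplus_{j\geq0}H^i(Z,jL)$. So we need the vanishing, for $i>0$ and $j\geq0$, of
\[H^i(Z,jL)=H^i\big(V,jL_P\boxtimes\OO(j)\big)\oplus H^i\big(V,(jL_P-B)\boxtimes\OO(j-1)\big).\]
We use the K\"unneth formula. For $j=0$ the first summand vanishes because $P$ is rational, and the second because $\OO(-1)$ has no cohomology. For $j\geq1$ the factors on $\PP^N$ have no higher cohomology. Neither has $jL_P=K_P+(B+M)+(j-1)L_P$, by the Kodaira vanishing theorem. The same theorem applies to $jL_P-B=K_P+(L_P+M)+(j-2)L_P$ if $j\geq2$. Finally $L_P-B=K_P+M$ has degree $-1$ on the fibres of the $\PP^1$-bundle $P\to S\times S$, so it has no cohomology at all.

\bigskip

{\bf The ideal $\JJ(R)$ is contained in $R_{\geq2}$.} By Theorem \ref{t:big}(1), $M_V$ is not big. Since $\pi$ is finite, $L-K_Z=\pi^*M_V$ is not big either, and Proposition \ref{p:notbig} applies.

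\bigskip

{\bf The ideal $\tau(R_p)$ contains a nonzero element of degree 1.} Let $p\gg0$. Then $R_p$ is the section ring of $L_p$ on the smooth double cover $Z_p$, the $g_i$ form a basis of $H^0(P_p,2B_p)$, the $Q_i$ have no common zero modulo $p$, and $M_p$ is big. For the rest of the proof we work modulo $p$, and we omit the subscript on varieties and line bundles.

The ring $R_p$ is regular away from the vertex, so $\tau(R_p)$ contains all the homogeneous elements of some large degree $j$. Taking $j$ large enough, we can fix $0\neq c_P\in H^0(P,jL_P)$. Then
\[c=\pi^*(c_P\boxtimes s_0^j)\in\tau(R_p).\]
As $M$ is now big, $K_P+B+qM-jL_P$ is effective for all $q\gg0$. Hence there are $q=p^e\geq j$ and a nonzero section $h_P\in H^0(P,K_P+B+qM)$ divisible by $c_P$. Write
\[g^{(q-1)/2}=\sum_{|\alpha|=q-1}\gamma_\alpha\boxtimes s^\alpha,\qquad\gamma_\alpha\in H^0(P,(q-1)B).\]

We claim that $\Tr^e(h_P\gamma_\beta)\neq0$ for some $\beta$. For $a\in\overline\FF_p^{\,N+1}$ put $g(a)=\sum_iQ_i(a)g_i$. Then
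\[\Tr^e\big(h_P\,g(a)^{(q-1)/2}\big)=\sum_\alpha(a^\alpha)^{1/q}\Tr^e(h_P\gamma_\alpha).\]
The quadrics $Q_i$ have no common zero, so they define a finite surjective endomorphism of the affine space of dimension $N+1$. Thus every element of $H^0(P,2B)\otimes\overline\FF_p$ equals $g(a)$ for some $a$. The claim now follows from Lemma \ref{l:square}.

For such a $\beta$, consider the monomial
\[u=s_0^q\prod_{i=0}^Ns_i^{q-1-\beta_i}.\]
Its degree is $-(N+1)+1+q(N+1)$, so $h=h_P\boxtimes u$ is a section of $K_V+B_V+qM_V$. On $\PP^N$, the trace sends a monomial $v$ to $(s_0\cdots s_Nv)^{1/q}/(s_0\cdots s_N)$ if this is a monomial, and to 0 otherwise. All the entries of $\alpha$ and $\beta$ lie between 0 and $q-1$. Therefore $\Tr^e(us^\alpha)=0$ for $\alpha\neq\beta$, while $\Tr^e(us^\beta)=s_0$. By \eqref{eq:cover},
\[\Tr^e(\pi^*h)=\pi^*\sum_\alpha\Tr^e(h_P\gamma_\alpha)\boxtimes\Tr^e(us^\alpha)=\pi^*\big(\Tr^e(h_P\gamma_\beta)\boxtimes s_0\big)\neq0.\]
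Since $q\geq j$, the section $\pi^*h$ is divisible by $c$. By Lemma \ref{l:degone}, $\Tr^e(\pi^*h)$ is an element of degree 1 of $\tau(R_p)$. Together with \eqref{eq:known}, this proves the theorem.
\end{proof}

\begin{remark}
Extending the scalars from $\QQ$ to any field of characteristic 0 changes nothing. The argument in characteristic $p$ works over every finite extension of $\FF_p$, so the two ideals differ for general $\mu$ in every model.
\end{remark}

\section{Some cases of equality}

In this section $R$ is any normal domain of dimension $d$, finitely generated over a field $K$ of characteristic 0. We keep the notation $\omega$ and $I_m$ of the previous section, and we set $I_{m,\mu}=R_\mu(-mK_{R_\mu})$. For a fixed $m$, this is the reduction of $I_m$ for general $\mu$. By \eqref{eq:maps}, however, the test ideal of $R_\mu$ depends on infinitely many of these ideals. We will bound all of them in terms of a single one, with an error that does not depend on $\mu$. The method is the one used by Hochster and Huneke to compare symbolic and ordinary powers in singular rings \cite[Section 3]{HH}.

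\begin{lemma}\label{l:uniform}
There is an ideal $\fc\subset R$, whose zero locus is contained in the singular locus of $R$, such that the following holds for general $\mu$. If $v$ is a discrete valuation of $\Frac R_\mu$ which is nonnegative on $R_\mu$, then
\[\frac{v(I_{n,\mu})}{n}\geq\frac{v(I_{m,\mu})-v(\fc_\mu)}{m}\quad\text{for all }m,n\geq1.\]
\end{lemma}

\begin{proof}
Let $\mm$ be a maximal ideal at which $R$ is regular. A general linear projection gives a Noether normalization $T=K[x_1,\ldots,x_d]\subset R$ unramified at $\mm$. Let $\mathfrak d$ be the kernel of the multiplication $R\otimes_TR\to R$. Since $\mathfrak d/\mathfrak d^2=\Omega_{R/T}$ vanishes at $\mm$, Nakayama's lemma gives an element $\sum_ia_i\otimes b_i$ annihilating $\mathfrak d$ and such that $g=\sum_ia_ib_i\notin\mm$. Let $\fc$ be generated by finitely many elements $g$ obtained in this way, with no common zero on the regular locus.

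For general $\mu$, each of the finitely many extensions $T_\mu\subset R_\mu$ involved is finite and generically separable, and the corresponding tensor still annihilates the kernel of the multiplication. Fix such a $\mu$, which we now omit from the notation, and fix one of the generators $g$.

Let $\iota$ run over the embeddings of $\Frac R$ into its algebraic closure that fix $T$. We have $(\iota(r)-r)\sum_i\iota(a_i)b_i=0$ for all $r\in R$. So $\sum_i\iota(a_i)b_i=0$ unless $\iota$ is the identity. These embeddings extend uniquely to $\Frac R^{1/q}$, and their sum is the field trace $\tr$ from $\Frac R^{1/q}$ to $\Frac T^{1/q}$. Hence
\[gy=\sum_i\tr(a_iy)\,b_i\quad\text{for all }y\in R^{1/q}.\]
As $\tr(R^{1/q})\subset T^{1/q}$, we obtain
\begin{equation}\label{eq:free}
gR^{1/q}\subset\bigoplus_{0\leq\alpha_1,\ldots,\alpha_d<q}R\,x^{\alpha/q}.
\end{equation}
The sum is direct because $x_1,\ldots,x_d$ is a separating transcendence basis.

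Take $\sigma\in I_{mq}$ and write $g\sigma^{1/q}=\sum_\alpha r_\alpha x^{\alpha/q}$. After localizing at a prime of height one, $I_m$ is generated by an element $z$, and $\sigma^{1/q}\in zR^{1/q}$. By \eqref{eq:free}, $z$ divides each $r_\alpha$ in this localization. Since $I_m$ is divisorial, $r_\alpha\in I_m$. Raising to the $q$th power, we have shown that
\[g^qI_{mq}\subset I_m^{[q]}.\]
Now let $\sigma\in I_n$ and $k=\lceil mq/n\rceil$. Then $\sigma^k\in I_{mq}$, so $qv(g)+kv(\sigma)\geq qv(I_m)$. Dividing by $mq$ and letting $q$ grow, we get $v(\sigma)/n\geq(v(I_m)-v(g))/m$. To conclude, choose the generator $g$ with the least value.
\end{proof}

\begin{theorem}\label{t:perturb}
Let $\fa\subset R$ be a nonzero ideal whose zero locus contains the singular locus of $R$, and let $0\leq s<t$ be real numbers. Then, for general $\mu$,
\[\JJ(R,\fa^t)_\mu\subset\tau(R_\mu,\fa_\mu^t)\subset\JJ(R,\fa^s)_\mu.\]
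\end{theorem}

\begin{proof}
The first inclusion is \eqref{eq:known}. For the second, let $\fc$ be as in Lemma \ref{l:uniform}. Choose $k$ such that $\fa^k\subset\fc$, and then $m$ such that $k/m\leq t-s$. Let $Y$ be a log resolution of $\fa I_m$, and let $J=\JJ_m(R,\fa^s)$. By \eqref{eq:mult}, $J$ is the module of global sections of a line bundle on $Y$, so its formation commutes with reduction for general $\mu$. In other words,
\[J_\mu=\{f\in R_\mu:\ w_E(f\omega_\mu)>\theta_E\ \text{ for all prime divisors }E\subset Y_\mu\},\]
where $\theta_E=\ord_E(I_{m,\mu})/m+s\ord_E(\fa_\mu)$.

Let $f\in J_\mu$ and $b\in\fa_\mu^{\lceil t(q-1)\rceil}$, and let $\varphi$ correspond to $\sigma\in I_{q-1,\mu}$ as in \eqref{eq:maps}. We have $\ord_E(\fc_\mu)\leq k\ord_E(\fa_\mu)$, so Lemma \ref{l:uniform} gives
\[\frac{\ord_E(\sigma b)}{q-1}\geq\frac{\ord_E(I_{m,\mu})}{m}+\Big(t-\frac km\Big)\ord_E(\fa_\mu)\geq\theta_E.\]
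Therefore $w_E(\sigma bf\omega_\mu)>q\theta_E$, and $w_E(\varphi(bf)\omega_\mu)>\theta_E$ by \eqref{eq:order}. This holds for every $E$, so $\varphi(bf)\in J_\mu$. By the minimality of the test ideal, $\tau(R_\mu,\fa_\mu^t)\subset J_\mu\subset\JJ(R,\fa^s)_\mu$.
\end{proof}

Recall that $t>0$ is a \emph{jumping number} of $\fa$ if $\JJ(R,\fa^s)\neq\JJ(R,\fa^t)$ for all $s<t$. By \eqref{eq:mult}, a small increase of $t$ does not change $\JJ(R,\fa^t)$. So there are only countably many jumping numbers, and $\JJ(R,\fa^t)=\JJ(R)$ for small $t$. Theorem \ref{t:perturb} thus gives the following.

\begin{cor}\label{c:jump}
Let $\fa$ be as in Theorem \ref{t:perturb}.
\begin{enumerate}
\item If $t>0$ is not a jumping number of $\fa$, then $\tau(R_\mu,\fa_\mu^t)=\JJ(R,\fa^t)_\mu$ for general $\mu$.
\item For each small enough $t>0$, we have $\tau(R_\mu,\fa_\mu^t)=\JJ(R)_\mu$ for general $\mu$.
\end{enumerate}
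\end{cor}

\begin{remark}
For a fixed $\mu$ one has $\tau(R_\mu,\fa_\mu^t)=\tau(R_\mu)$ for all small $t$. So Theorem \ref{t:main} says that the limits $t\to0$ and $p\to\infty$ cannot be exchanged.
\end{remark}

Let $(O,\mathfrak n)$ be an $F$-finite local domain of dimension $d$, and let $\mathfrak n_e$ be the ideal of the $f\in O$ such that $\varphi(f)\in\mathfrak n$ for all $\varphi\in\Hom_O(F^e_*O,O)$. The \emph{$F$-signature} of $O$ is the limit of $\length(O/\mathfrak n_e)/q^d$, see \cite{Tu}. The estimate in the next proof is in the spirit of \cite{BST}.

\begin{cor}\label{c:signature}
Let $\mm\subset R$ be a maximal ideal with residue field $K$. Assume that there is $\delta>0$ such that the $F$-signature of $R_\mu$ at $\mm_\mu$ is at least $\delta$ for a dense set of closed points $\mu$. Then $R$ is of klt type in a neighbourhood of $\mm$.
\end{cor}

\begin{proof}
Suppose that $\JJ(R)\subset\mm$. Choose $0\neq h\in\mm$ vanishing on the singular locus, and extend it to a system of parameters $h,x_2,\ldots,x_d$ of $R_\mm$. Let $C$ be the colength of the ideal they generate; it is the same in $(R_\mu)_{\mm_\mu}$ for general $\mu$. Set $t=\delta/(2C)$.

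By Theorem \ref{t:perturb}, $\tau(R_\mu,(h)^t)\subset\mm_\mu$ for general $\mu$. This test ideal contains some power $h^j$, because $R_\mu[1/h]$ is regular. So the ideal $\mathfrak n_e$ of $(R_\mu)_{\mm_\mu}$ contains $h^{j+\lceil t(q-1)\rceil}$. It also contains $x_2^q,\ldots,x_d^q$. Its colength is then at most $C(j+\lceil t(q-1)\rceil)q^{d-1}$. Hence the $F$-signature is at most $Ct=\delta/2$ for general $\mu$, a contradiction.
\end{proof}

\section{Examples in dimension three}

The ring of Theorem \ref{t:main} has large dimension. Question \ref{q1} has a positive answer in dimension 2 by \cite{dFDTT}, and we end by showing that it fails in dimension 3. The input is the known behaviour of the Fermat quartic (see \cite{HM} and \cite{Br}), which we recall in the form that we need.

\begin{example}\label{e:fermat}
Let $C\subset\PP^2_\QQ$ be the curve $x^4+y^4+z^4=0$. Let $\EE$ be the kernel of $(x,y,z):\OO_C^3\to\OO_C(1)$, a bundle of rank 2 and degree $-4$. On the ruled surface $\rho:P=\PP(\EE)\to C$ consider $M=2\xi-\rho^*\det\EE$, where $\xi=\OO_P(1)$. Then:
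\begin{enumerate}
\item $M$ is not big;
\item $M_p$ is not big if $p\equiv1\pmod 8$;
\item $M_p$ is big if $p\equiv5\pmod 8$.
\end{enumerate}
\end{example}

\begin{proof}
We have $M^2=0$. Moreover $M$ is nef as soon as all the finite pull-backs of $\EE$ are semistable, and then it is not big.

(1). The dual of a line subbundle of $\EE\subset\OO_C^3$ is globally generated. It is not trivial, because $H^0(C,\EE)=0$, so its degree is at least 2. Thus $\EE$ is semistable, and in characteristic 0 this passes to finite pull-backs.

(2). For these primes the Hilbert--Kunz multiplicity of the cone over $C_p$ is 3 by \cite{HM}. For a smooth plane quartic this is equivalent to the semistability of all the Frobenius pull-backs of $\EE_p$, see \cite{Br2,Tr}. Hence all the finite pull-backs of $\EE_p$ are semistable.

(3). Write $p=4k+1$ with $k$ odd. Since $3(k+1)/2>(3k+1)/2$, a dimension count shows that the binary forms $X^k,Y^k,(X+Y)^k$ have a nonzero syzygy with entries of degree $(k-1)/2$. Substitute $X=x^4$ and $Y=y^4$, and multiply by $xyz$. We get a nonzero syzygy of $x^p,y^p,z^p$ on $C_p$ with entries of degree $2k$, that is, a nonzero section of $(F^*\EE_p)(2k)$. It defines an effective and relatively ample divisor $\Sigma$ on $\PP(F^*\EE_p)$. The pull-back of $M_p$ under the finite map $\PP(F^*\EE_p)\to P_p$ is numerically equivalent to $2\Sigma$ plus $4p-16k=4$ fibres. This class is big, so $M_p$ is big.
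\end{proof}

\begin{theorem}\label{t:three}
There is a 3-dimensional normal graded domain $R$ with an isolated singularity, finitely generated over a field of characteristic 0, such that no ideal $J\subset R$ satisfies $J_\mu=\tau(R_\mu)$ for general $\mu$.
\end{theorem}

\begin{proof}
Let $P$ and $M$ be as in Example \ref{e:fermat}. Let $B$ be the $k$th multiple of a very ample line bundle on $P$, with $k\geq2$ so large that $L_P=K_P+B+M$ is ample. Fix a basis $g_0,\ldots,g_N$ of $H^0(P,2B)$, and let $K=\QQ(a_0,\ldots,a_N)$, where the $a_i$ are indeterminates. Let $\pi:Z\to P_K$ be the double cover given by $g=\sum_ia_ig_i$; it is smooth by Bertini's theorem. We take for $R$ the section ring of $L=\pi^*L_P$, so that $L-K_Z=\pi^*M$. The models can be taken over a ring $A$ obtained by inverting one element of $\ZZ[a_0,\ldots,a_N]$.

By Example \ref{e:fermat}(2) and Proposition \ref{p:notbig}, we have $\tau(R_\mu)\subset(R_\mu)_{\geq2}$ for general $\mu$ of characteristic $p\equiv1\pmod 8$. These points are dense in $\Spec A$.

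On the other hand, $\JJ(R)$ is trivial away from the vertex. So there are $j$ and a nonzero $c_P\in H^0(P,jL_P)$ with $\pi^*c_P\in\JJ(R)$. By \eqref{eq:known}, $\pi^*c_P$ reduces to an element of $\tau(R_\mu)$ for general $\mu$. Let $p\equiv5\pmod 8$ be large. By Example \ref{e:fermat}(3), for some $q$ there is a nonzero section $h$ of $K_P+B+qM$ on $P_p$ which is divisible by $c_P$. The $q$th powers of the coordinates of
\[\Tr^e\Big(h\,\big(\textstyle\sum_ia_ig_i\big)^{(q-1)/2}\Big)\]
are polynomial functions of $(a_0,\ldots,a_N)\in\overline\FF_p^{\,N+1}$. By Lemma \ref{l:square} they are not all zero. By \eqref{eq:cover} and Lemma \ref{l:degone}, $\tau(R_\mu)$ contains a nonzero element of degree 1 for all the closed points $\mu$ of a dense open subset of $\Spec A/pA$. As $p$ varies, these points are also dense in $\Spec A$.

Now let $J\subset R$ be an ideal. If $J\subset R_{\geq2}$, then $J_\mu\subset(R_\mu)_{\geq2}$ for general $\mu$. Otherwise $J_\mu\not\subset(R_\mu)_{\geq2}$ for general $\mu$. In each case $J_\mu\neq\tau(R_\mu)$ on a dense set of closed points.
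\end{proof}

\end{document}
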